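\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{}{;}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Minimax Optimal Denoising of Exponential Sums\\ without Frequency Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract}
Optimal guarantees for denoising a sum of sinusoids usually require the frequencies to be well separated. We consider a signal of length $n$ that satisfies an unknown linear recurrence of order $s$, with no restriction on its roots or amplitudes. We show that the minimax squared error is of order $\sigma^2s\log(en/s)$, as for $s$-sparse vectors, and that it is attained in polynomial time. The best previous bound known to us is larger by a factor $\log(en)\log^2(es)$. The estimator alternates two stages in the frequency domain. The first fits a piecewise constant correction with deliberately too many break points. The second prunes the result to a recurrence of order $4s$ by linear programming. On its own, the second stage is a constant-factor approximation algorithm for least squares fitting of exponential sums, at the price of this larger order. An information criterion adapts the estimator to unknown $s$, and the guarantees extend to misspecified signals and dependent noise.

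\medskip
\noindent\textbf{Keywords:} Line spectral estimation; Linear recurrence; Minimax rate; Structural break; Rational approximation.

\section{Introduction}\label{sec:intro}

Sums of complex exponentials are the basic signal model in spectral analysis, array processing, spectroscopy and system identification \citep{StoicaMoses}. A sum $x_t=\sum_{j\le s}c_jz_j^t$ satisfies a linear recurrence of order $s$, and so do its limits as the roots $z_j$ collide. Suppose that $n$ consecutive values of such a signal are observed in noise of level $\sigma$. If the $z_j$ are known to be $n$-th roots of unity, the signal is sparse in the Fourier basis, and the optimal squared error is of order $\sigma^2s\log(en/s)$. It is natural to ask whether an efficient estimator can do as well when the roots are arbitrary.

Most guarantees exclude nearby roots. Subspace methods recover the frequencies under a separation condition \citep{Moitra,FannjiangLi}, and the error of any frequency estimate deteriorates rapidly as they cluster \citep{DiabBatenkov}. For denoising, \citet{Tang} show that the atomic norm analogue of the lasso has error $O(\sigma^2s\log n)$ when the roots lie on the unit circle and the frequencies are $4/n$ apart. Without separation, the bound available for this estimator grows with the amplitudes \citep{Bhaskar}.

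A second line of work, going back to \citet{Nemirovski} and \citet{Goldenshluger}, estimates the signal without estimating its roots. It fits a linear filter to the data by convex programming, which led to bounds polynomial in $s$ \citep{Harchaoui15,Ostrovsky16}. The strongest result of this kind that we know is due to \citet{Ostrovskii24}. For Gaussian noise and known $s$, his tractable estimator has squared error of order
\[
\sigma^2\{s\log(en)+\log(1/\alpha)\}\,\log^2(es)\,\log(en/s)
\]
with probability $1-\alpha$. This leaves open the exact rate, and whether it can be attained efficiently.

Least squares over all recurrences of order $s$ is a nonconvex problem. In practice it is treated by iterations with no global guarantee \citep{Bresler,Cadzow,Markovsky}. For the related problem of interpolating undamped signals in continuous time, \citet{Chen} give an efficient algorithm that returns $\mathrm{poly}(s)$ frequencies. \citet{Liu} reduce this to $s$ times logarithmic factors for bounded amplitudes, with a logarithmic loss in the error.

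In this paper we settle the denoising question. We construct a polynomial-time estimator $\widehat x$ such that, for every $x\in\C^n$, with probability at least $1-e^{-u}$,
\begin{equation}\label{eq:main}
\|\widehat x-x\|^2\le C\min_{1\le s\le n}\left\{\dist(x,\cX_s)^2+\sigma^2s\log(en/s)\right\}+C\sigma^2u .
\end{equation}
Here $\cX_s$ is the set of solutions of recurrences of order $s$, and $C$ is an absolute constant. The rate is minimax optimal for all $s$ and $n$. If $x\in\cX_s$, the estimate is itself a solution of a recurrence of order $O(s)$, with high probability.

The design has a parallel in the work of \citet{Safikhani} on structural breaks in vector autoregressions, which builds on \citet{HarchaouiLevy} and \citet{Chan}. Their regression is too degenerate for parameter recovery. They therefore fit a piecewise constant model with too many breaks, prove only that it predicts well, and remove the surplus in a second stage. We carry their structural-break viewpoint to the frequency axis. There, the \emph{error} of any low-order fit is nearly piecewise constant, however close the roots are. An over-selected set of breaks captures most of this error, and pruning the corrected fit restores a low order. Repeating the two stages drives the error down to the noise floor. We select the breaks by dynamic programming instead of a total variation penalty, and our pruning step is different from theirs.

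The remaining ingredients also have precedents. Rational structure in the discrete Fourier transform is used by \citet{Derevianko}, and the geometric histograms are those of \citet{Birge}. Uniform rational approximation by linear programming is classical \citep{CheneyLoeb}, and absorbing outliers in a denominator is the error-locator device of \citet{Welch}. Our tolerance updates resemble the local-ratio method \citep{BarYehuda} and the reweighting of \citet{Clarkson}. Alternating two approximate projections follows \citet{Hegde}. The main new observation is that, once the order is over-parameterized, every certificate of infeasibility of the linear program contains a constant fraction of points at which the best fit has a large residual.

Section~\ref{sec:model} introduces the model and the two stages. Section~\ref{sec:theory} states their error bounds and treats the cases of known and unknown order. Section~\ref{sec:disc} discusses limitations. All proofs are in the Appendix.

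\section{Model and Method}\label{sec:model}

We observe $y_t=x_t+\xi_t$ for $t=0,\dots,n-1$. For $k\ge1$, let $\cX_k$ be the set of $x\in\C^n$ for which some nonzero $(a_0,\dots,a_k)\in\C^{k+1}$ satisfies
\begin{equation}\label{eq:rec}
\sum_{j=0}^ka_jx_{t-j}=0,\qquad k\le t\le n-1 .
\end{equation}
This set contains all sums of $k$ damped, undamped or growing exponentials, and all exponential polynomials of total order $k$. It is closed, because the coefficients can be normalized to the unit sphere. Throughout, $\|\cdot\|$ is the Euclidean norm, $C$ is an absolute constant that may change between occurrences, and $\psi(k)=k\log(en/k)$.

Put $w_l=e^{2\pi il/n}$ and $X_l=n^{-1/2}\sum_tx_tw_l^t$ for $l=1,\dots,n$. Define $Y$ and $\Xi$ from $y$ and $\xi$ in the same way. This transform is unitary. By Lemma~\ref{lem:dft}, it maps $\cX_k$ onto
\[
\cR_k=\left\{F\in\C^n:\ q(w_l)F_l=p(w_l)\text{ for all }l,\text{ for some polynomials }q\not\equiv0,\ p\text{ with }\deg q\le k,\ \deg p<k\right\}.
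\]
Clearing denominators shows that $\cR_k-\cR_{k'}\subset\cR_{k+k'}$. We work with $Y=X+\Xi$ and transform back at the end.

Let $\cP$ be a partition of $\{1,\dots,n\}$ into $|\cP|$ intervals, and let $\gamma=2^{-11}$. We cut each interval further into \emph{cells}. Renumber its points $1,\dots,m$, and start a new cell at each term not exceeding $m$ of the sequence
\begin{equation}\label{eq:mesh}
b_1=1,\qquad b_{j+1}=b_j+\lfloor\gamma b_j\rfloor+1 .
\end{equation}
Do the same from the right end of the interval, and keep both sets of cuts. Let $\Pi_\cP$ be the orthogonal projection that replaces a vector by its cell averages, and set
\[
L(\cP)=\sum_{I\in\cP}\log(e|I|).
\]

Given an order $s$ and a current fit $R\in\cR_{4s}$, the first stage segments the residual and adds the fitted step function to $R$:
\begin{equation}\label{eq:stage1}
\widehat\cP\in\operatorname*{argmax}_{|\cP|\le135s}\|\Pi_\cP(Y-R)\|^2,\qquad Z=R+\Pi_{\widehat\cP}(Y-R).
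\end{equation}
The criterion is a sum over the intervals of $\cP$, so dynamic programming \citep{Bellman} maximizes it in $O(n^3)$ operations.

\subsection{Refining the Initial Estimate}\label{sec:prune}

The vector $Z$ may have of order $\psi(s)$ breaks, and it need not satisfy any short recurrence. The second stage removes this surplus. Fix an integer $d\ge s$. The unknowns are the coefficients of
\[
P(w)=\sum_{j=-d}^{d-1}p_jw^j,\qquad Q(w)=\sum_{j=-d}^{d}q_jw^j,\qquad q_{-j}=\overline{q_j}.
\]
They range over a real space of dimension $6d+1$, and $Q$ is real on the unit circle. For a tolerance $\eta_l>0$, let $\cK_l$ be the polyhedron defined by
\begin{equation}\label{eq:lp}
Q(w_l)\ge1,\qquad |\re\{Z_lQ(w_l)-P(w_l)\}|\le\eta_lQ(w_l),\qquad|\im\{Z_lQ(w_l)-P(w_l)\}|\le\eta_lQ(w_l).
\end{equation}
Call $S\subset\{1,\dots,n\}$ \emph{infeasible} if $\bigcap_{l\in S}\cK_l=\emptyset$. Given an accuracy $\delta>0$, the procedure $\mathrm{Prune}_{s,d}(Z,\delta)$ starts with $\tau=\delta/n$ and runs as follows.
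\begin{enumerate}
\item Set the counters $k_1=\dots=k_n=1$. The tolerances are always $\eta_l=\tau\lceil\sqrt{k_l}\,\rceil$.
\item If some $(P,Q)$ lies in every $\cK_l$, return the vector $(P(w_l)/Q(w_l))_{l\le n}$.
\item If $\lfloor n/(d-s+1)\rfloor$ updates have already been made with this $\tau$, double $\tau$ and go to Step~1.
\item Otherwise make an \emph{update}. Start from $S=\{1,\dots,n\}$, and delete each index in turn if the set stays infeasible without it. Add one to $k_l$ for each $l$ left in $S$, and go to Step~2.
\end{enumerate}
The backward elimination in Step~4 solves $n$ linear programs and ends with an inclusion-minimal infeasible set.

The full estimator alternates the stages. Let $\sigma$ be the noise level of Section~\ref{sec:assume}. Write $\mathrm{Fit}(Z)$ for the output of $\mathrm{Prune}_{s,2s}(\widetilde Z,\sigma)$, where $\widetilde Z$ is a rounding of $Z$ to rational coordinates with $\|\widetilde Z-Z\|\le\sigma$. Set $R_0=\mathrm{Fit}(Y)$. Given $R_j$, compute $Z$ from \eqref{eq:stage1} with $R=R_j$, and set $R_{j+1}=\mathrm{Fit}(Z)$. The estimate is $\widehat X^{(s)}=R_{\lceil\log_2n\rceil}$, and its inverse transform is denoted by $\widehat x^{(s)}$.

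\section{Theoretical Analysis}\label{sec:theory}

\subsection{Assumptions}\label{sec:assume}

We assume nothing about the signal. The conditions on the noise are the following.
\begin{itemize}
\item[A1] For all $a\in\C^n$, $\ \mathbb{E}\exp(\re\langle a,\xi\rangle)\le\exp(\sigma^2\|a\|^2/2)$.
\item[A2] The number $\sigma>0$ is known.
\end{itemize}
Assumption~A1 covers real and complex white Gaussian noise, independent sub-Gaussian noise, and centered stationary Gaussian noise with bounded spectral density. It is invariant under unitary maps, so $\Xi$ satisfies it too. When $s$ is known, $\sigma$ enters the algorithm only as a numerical tolerance.

\subsection{Prediction Error of the Two Stages}

The two results of this section are deterministic. The first says that the over-selected fit removes most of the current error.

\begin{theorem}\label{thm:stage1}
Let $X^*\in\cR_s$ and $R\in\cR_{4s}$, and put $N=\max_{|\cP|\le135s}\|\Pi_\cP(Y-X^*)\|$. The vector $Z$ in \eqref{eq:stage1} satisfies
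\[
\|Z-X^*\|\le\tfrac1{32}\|R-X^*\|+102N .
\]
\end{theorem}

The second says that pruning gives back only a constant factor.

\begin{theorem}\label{thm:prune}
Let $Z\in\C^n$, $1\le s\le d$, $\delta>0$ and $\beta=(6d+2)/(d-s+1)$. After solving $O(n^2\log(2+n\|Z\|/\delta))$ linear programs, $\mathrm{Prune}_{s,d}(Z,\delta)$ returns $F\in\cR_{2d}$ with
\[
\|F-Z\|\le4\sqrt{1+\beta}\,\max\{\dist(Z,\cR_s),\delta\}.
\]
For $d=2s$, the output lies in $\cR_{4s}$ and the factor is at most $15$.
\end{theorem}

In the time domain, Theorem~\ref{thm:prune} takes any data vector and finds a recurrence of order $4s$ whose residual is within a factor $15$ of the best residual of order $s$, up to the accuracy $\delta$. We know of no earlier polynomial-time algorithm that loses only constant factors in both order and error. Applying it once to $Y$ is not enough for denoising, since this guarantees only a squared error of order $n\sigma^2$.

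\subsection{The Case of Known $s$}

Theorems~\ref{thm:stage1} and~\ref{thm:prune} together halve the error in each round, until it reaches the level $N$.

\begin{theorem}\label{thm:known}
Suppose A1 and A2 hold. For every $x\in\C^n$ and $u\ge0$, with probability at least $1-e^{-u}$, simultaneously for all $1\le s\le n$,
\[
\|\widehat x^{(s)}-x\|^2\le C\left\{\dist(x,\cX_s)^2+\sigma^2\psi(s)+\sigma^2u\right\}.
\]
Moreover, $\widehat x^{(s)}\in\cX_{4s}$ always.
\end{theorem}

\subsection{The Case of Unknown $s$}

To choose the order, we measure how much piecewise constant structure remains in a residual. With $c_1=2^{18}$, let
\[
T(V)=\max\Big\{0,\ \max_{\cP}\big(\|\Pi_\cP V\|^2-2c_1\sigma^2L(\cP)\big)\Big\},
\]
which is again computed by dynamic programming. Define the information criterion
\[
\mathrm{IC}(k)=T(Y-\widehat X^{(k)})+\sigma^2\psi(k),\qquad 1\le k\le n .
\]
Let $\widehat s$ minimize $\mathrm{IC}$ to within $\sigma^2$, and put $\widehat x=\widehat x^{(\widehat s)}$.

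\begin{theorem}\label{thm:unknown}
Suppose A1 and A2 hold. For every $x\in\C^n$ and $u\ge0$, the bound \eqref{eq:main} holds with probability at least $1-e^{-u}$. If $x\in\cX_s$ with $s\le n$, then $\widehat s\le Cs$ with probability at least $1-e^{-\psi(s)}$.
\end{theorem}

\subsection{Minimax Optimality}

\begin{theorem}\label{thm:minimax}
Let the real and imaginary parts of the $\xi_t$ be independent $N(0,\sigma^2)$ variables. There is an absolute constant $c>0$ such that, for all $1\le s\le n$,
\[
c\,\sigma^2s\log\frac{en}{s}\ \le\ \inf_{\widetilde x}\sup_{x\in\cX_s}\mathbb{E}\|\widetilde x-x\|^2\ \le\ \sup_{x\in\cX_s}\mathbb{E}\|\widehat x-x\|^2\ \le\ C\sigma^2s\log\frac{en}{s},
\]
where the infimum is over all estimators.
\end{theorem}

Thus clustered, repeated and damped roots cost at most a constant factor compared with frequencies on the Fourier grid.

\medskip
\noindent\textbf{Remark 1}. The estimator uses polynomially many arithmetic operations and linear programs. For rational $y$ and $\sigma$, the coefficients of these programs lie in the field generated by the $4n$-th roots of unity. Linear programs over a real algebraic number field can be solved in time polynomial in their dimension, their size and the degree of the field \citep{AdlerBeling}. The rounding in $\mathrm{Fit}$ keeps sizes from growing between rounds. The running time is therefore polynomial in $n$ and in the bit lengths of $y$ and $\sigma$.

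\medskip
\noindent\textbf{Remark 2}. Theorem~\ref{thm:prune} extends to output-error fitting of a system driven by a known input $v\in\C^n$ with transform $V$. Replace the right side of \eqref{eq:rec} by $\sum_{j\le k}h_jv_{t-j}$, with unknown $h_j$. The proof of Lemma~\ref{lem:dft} turns this into $q(w_l)X_l=p(w_l)+h(w_l)V_l$ with $\deg h\le k$. In \eqref{eq:lp} and in the output, replace $P(w_l)$ by $P(w_l)+H(w_l)V_l$, where $H$ has powers $-d,\dots,d$. The proof of Lemma~\ref{lem:cert} goes through with $H=\lambda h\bar qD$. There are now $10d+3$ real unknowns, so the theorem holds with $\beta=(10d+4)/(d-s+1)$.

\section{Discussion}\label{sec:disc}

We have shown that signals satisfying an unknown recurrence can be denoised at the rate of sparse vectors, in polynomial time and without knowing the order. The analysis never locates a root. It uses two facts: the difference of two fits has few monotone pieces in the frequency domain, and a denominator of larger degree can absorb outliers.

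The results have limitations. The constants are large, and we have run no numerical experiments. The fitted recurrence has order $4s$, and its roots need not lie on the unit circle even when the true ones do. In particular, we do not resolve the question of \citet{Liu} on interpolation with fewer undamped frequencies. Whether the minimax rate can be attained efficiently with order exactly $s$ remains open, as does the extension to signals indexed by several variables.

\section*{Appendix}

\subsection*{Appendix A: Technical Lemmas}

\begin{lemma}\label{lem:dft}
For every $k\ge1$, $x\in\cX_k$ if and only if $X\in\cR_k$.
\end{lemma}

\begin{proof}
If $k\ge n$, both sets equal $\C^n$. Let $k<n$ and $q(w)=\sum_{j\le k}a_jw^j$. Let $p$ be the remainder of $n^{-1/2}q(w)\sum_tx_tw^t$ modulo $w^n-1$. It is the unique polynomial of degree less than $n$ with $p(w_l)=q(w_l)X_l$ for all $l$. The product has degree at most $n-1+k$. Hence, for $k\le t\le n-1$, the coefficient of $w^t$ in $p$ is $n^{-1/2}\sum_ja_jx_{t-j}$. So \eqref{eq:rec} holds exactly when $\deg p<k$.
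\end{proof}

\begin{lemma}\label{lem:head}
For every $G\in\cR_k$ there is a partition with $|\cP|\le27k$ and $\|G-\Pi_\cP G\|^2\le\gamma\|G\|^2$.
\end{lemma}

\begin{proof}
First let $g_1\ge\dots\ge g_m\ge0$, and put $g_{m+1}=0$. A cell $[a,b]$ of the one-sided mesh \eqref{eq:mesh} has $b-a\le\gamma a$. Therefore
\[
\sum_{l=a}^b(g_l-g_b)^2\le(b-a)(g_a^2-g_b^2)\le\gamma\sum_{l=a}^{b-1}l\,(g_l^2-g_{l+1}^2).
\]
Summing over the cells gives at most $\gamma\sum_{l\le m}l(g_l^2-g_{l+1}^2)=\gamma\sum_lg_l^2$. Our cells refine the meshes from both ends. Consequently, cell averaging has squared error at most $\gamma\|g\|^2$ for every real monotone sequence $g$ of constant sign on an interval of $\cP$.

Now let $q(w_l)G_l=p(w_l)$ as in the definition of $\cR_k$. For $w=e^{i\theta}$, write $Q=|q|^2$ and $p\bar q=P_1+iP_2$. Here $Q,P_1,P_2$ are real trigonometric polynomials in $\theta$ of degree at most $k$. At each node $\theta=2\pi l/n$ with $Q\ne0$, we have $G_l=(P_1+iP_2)/Q$.

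Mark the zeros in $(0,2\pi]$ of the five functions
\[
Q,\quad P_1,\quad P_2,\quad P_1'Q-P_1Q',\quad P_2'Q-P_2Q',
\]
ignoring any function that vanishes identically. There are at most $k+2k+2k+4k+4k=13k$ marks. On each interval free of marks, $P_1/Q$ and $P_2/Q$ are monotone and of constant sign.

Let each marked node be a singleton of $\cP$, and group the other nodes by the mark-free interval that contains them. This gives at most $26k+1$ intervals. Singletons contribute no error. On every other interval, apply the first paragraph to $\re G$ and to $\im G$, and sum.
\end{proof}

\begin{lemma}\label{lem:noise}
(a) If $1\le k\le n$, $\kappa\ge1$ and $|\cP|\le\kappa k$, then $L(\cP)\le\kappa\psi(k)$.

(b) Under A1, for every $u\ge0$, the following event $\mathcal E_u$ has probability at least $1-e^{-u}$:
\[
\|\Pi_\cP\Xi\|^2\le c_1\sigma^2\{L(\cP)+u\}\qquad\text{for all }\cP .
\]
\end{lemma}

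\begin{proof}
(a) Concavity of the logarithm gives $L(\cP)\le\psi(|\cP|)$. If $|\cP|\le k$, use that $\psi$ increases on $[1,n]$. Otherwise $\psi(|\cP|)\le|\cP|\log(en/k)\le\kappa\psi(k)$.

(b) Since $b_{j+1}\ge(1+\gamma)b_j$, a one-sided mesh on $m$ points has at most $(2/\gamma)\log(em)$ cells. The range of $\Pi_\cP$ therefore has complex dimension $r\le4L(\cP)/\gamma$. Its unit sphere has a $\frac12$-net of size at most $5^{2r}$, and $\|\Pi_\cP\Xi\|\le2\max_a\re\langle a,\Xi\rangle$, where $a$ ranges over the net. By A1, the Chernoff bound and a union bound,
\[
\mathbb{P}\left(\|\Pi_\cP\Xi\|^2>8\sigma^2(2r\log5+t)\right)\le e^{-t},\qquad t\ge0.
\]
Take $t=2L(\cP)+u$. The threshold is then at most $(128/\gamma)\sigma^2\{L(\cP)+u\}$, and $128/\gamma=c_1$. A partition is determined by the sequence of its lengths, so
\[
\sum_\cP e^{-2L(\cP)}\le\sum_{K\ge1}\Big(\sum_{m\ge1}\frac1{e^2m^2}\Big)^K<1 .
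\]
A union bound over $\cP$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:cert}
Let $d\ge s$, let the tolerances $\eta_l$ be positive, and let $S$ be an inclusion-minimal infeasible set. Then $|S|\le6d+2$. Moreover, for every $F^*\in\cR_s$,
\[
\big|\{l\in S:\ |Z_l-F^*_l|\ge\eta_l\}\big|\ge d-s+1 .
\]
\end{lemma}

\begin{proof}
The sets $\cK_l$ are convex subsets of $\mathbb{R}^{6d+1}$, so the first claim is Helly's theorem.

Let $B$ be the set in the second claim, and suppose that $|B|\le d-s$. We construct a point of $\bigcap_{l\in S}\cK_l$. Let $q(w_l)F^*_l=p(w_l)$ with $q\not\equiv0$, $\deg q\le s$ and $\deg p<s$. On the unit circle, define
\[
D(w)=\prod_{l\in B}|w-w_l|^2,\qquad Q_0=|q|^2D,\qquad P_0=p\,\bar q\,D .
\]
Since $\bar w=w^{-1}$, the function $Q_0$ has powers in $[-d,d]$ and $P_0$ has powers in $[-d,d-1]$. Also $Q_0\ge0$, and $P_0(w_l)=F^*_lQ_0(w_l)$ for every $l$.

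The set $E=\{l:Q_0(w_l)=0\}$ contains $B$ and has at most $s+|B|\le d$ elements. Choose a polynomial $P_1$ of degree less than $d$ with $P_1(w_l)=Z_l$ for all $l\in E$. For $\lambda>0$, put
\[
P=P_1+\lambda P_0,\qquad Q=1+\lambda Q_0 .
\]
Then $Q(w_l)\ge1$ for all $l$, and
\[
Z_lQ(w_l)-P(w_l)=\{Z_l-P_1(w_l)\}+\lambda Q_0(w_l)(Z_l-F^*_l).
\]
For $l\in E$ the right side is zero. For $l\in S\setminus E$ we have $Q_0(w_l)>0$ and $|Z_l-F^*_l|<\eta_l$. Its modulus is then at most $\eta_lQ(w_l)$ once $\lambda$ is large. So \eqref{eq:lp} holds on all of $S$ for large $\lambda$, which contradicts infeasibility.
\end{proof}

\subsection*{Appendix B: Proof of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:stage1}]
Put $G=X^*-R\in\cR_{5s}$ and $W=Y-X^*$, so that $Y-R=G+W$. Lemma~\ref{lem:head} gives a partition with at most $135s$ intervals whose projection $\Pi_0$ satisfies $\|\Pi_0G\|^2\ge(1-\gamma)\|G\|^2$. Write $\widehat\Pi=\Pi_{\widehat\cP}$. By the choice of $\widehat\cP$,
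\[
\|\widehat\Pi G\|\ge\|\widehat\Pi(G+W)\|-N\ge\|\Pi_0(G+W)\|-N\ge\|\Pi_0G\|-2N .
\]
It follows that $\|\widehat\Pi G\|^2\ge\|\Pi_0G\|^2-4N\|\Pi_0G\|$; this is trivial when $\|\Pi_0G\|<2N$. Hence
\[
\|G-\widehat\Pi G\|^2\le\gamma\|G\|^2+4N\|G\|\le2\gamma\|G\|^2+4N^2/\gamma .
\]
The two terms of $Z-X^*=\widehat\Pi W-(G-\widehat\Pi G)$ are orthogonal, so $\|Z-X^*\|^2\le2\gamma\|G\|^2+5N^2/\gamma$. Finally, $\sqrt{2\gamma}=1/32$ and $\sqrt{5/\gamma}<102$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prune}]
Suppose first that the procedure returns $F$ at some value of $\tau$. The polynomial $w^dQ$ is nonzero and has degree at most $2d$, and $w^dP$ has degree less than $2d$. Thus $F\in\cR_{2d}$.

At most $n/(d-s+1)$ updates were made with this $\tau$. By Lemma~\ref{lem:cert}, each raised at most $6d+2$ counters, so $\sum_lk_l\le(1+\beta)n$. Using \eqref{eq:lp} and $\lceil\sqrt k\,\rceil^2\le2k$, we get
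\begin{equation}\label{eq:err}
\|F-Z\|^2\le2\sum_l\eta_l^2\le4(1+\beta)\,n\tau^2 .
\end{equation}

Next let $F^*$ be a nearest point to $Z$ in $\cR_s$. We show that $\tau$ is not doubled if $n\tau^2\ge\|Z-F^*\|^2$. Call an increment of $k_l$ \emph{charged} if $|Z_l-F^*_l|\ge\eta_l$ just before it is made. At that moment $1\le k_l\le|Z_l-F_l^*|^2/\tau^2$. Index $l$ therefore receives at most $|Z_l-F^*_l|^2/\tau^2$ charged increments, and there are at most $n$ in total.

By Lemma~\ref{lem:cert}, each update makes at least $d-s+1$ charged increments. If the system were still infeasible after $\lfloor n/(d-s+1)\rfloor$ updates, one further update would bring their number above $n$. This is impossible, so the procedure returns at Step~2.

The final value of $\tau$ is thus either $\delta/n$, or satisfies $n(\tau/2)^2<\dist(Z,\cR_s)^2$. In both cases $n\tau^2\le4\max\{\dist(Z,\cR_s),\delta\}^2$, and \eqref{eq:err} gives the error bound. Since $0\in\cR_s$, at most $O(\log(2+n\|Z\|/\delta))$ values of $\tau$ are tried. Each requires $O(n^2)$ linear programs. For $d=2s$ we have $\beta<12$, and $4\sqrt{13}<15$.
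\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:known}]
Work on the event $\mathcal E_u$, and fix $s$. Let $X^*$ be a nearest point to $X$ in $\cR_s$, and put $\Delta=\|X-X^*\|=\dist(x,\cX_s)$. By Lemma~\ref{lem:noise}, the quantity $N$ of Theorem~\ref{thm:stage1} satisfies
\begin{equation}\label{eq:N}
N\le\Delta+\sigma\sqrt{c_1\{135\psi(s)+u\}} .
\end{equation}
For any $Z$, Theorem~\ref{thm:prune} gives $\mathrm{Fit}(Z)\in\cR_{4s}$ and
\begin{equation}\label{eq:fit}
\|\mathrm{Fit}(Z)-X^*\|\le16\|\widetilde Z-X^*\|+15\sigma\le16\|Z-X^*\|+31\sigma .
\end{equation}

Let $e_j=\|R_j-X^*\|$. Each index is a singleton in some partition with at most three intervals. Hence every coordinate of $Y-X^*$ has modulus at most $N$, and \eqref{eq:fit} yields $e_0\le16\sqrt n\,N+31\sigma$. Combining \eqref{eq:fit} with Theorem~\ref{thm:stage1} gives
\[
e_{j+1}\le\tfrac12e_j+1632N+31\sigma .
\]
After $\lceil\log_2n\rceil$ rounds the error is at most $e_0/n+2(1632N+31\sigma)\le C(N+\sigma)$. Therefore $\|\widehat X^{(s)}-X\|\le\Delta+C(N+\sigma)$. The bound follows from \eqref{eq:N} and $\psi(s)\ge1$, and $\widehat x^{(s)}\in\cX_{4s}$ follows from Lemma~\ref{lem:dft}.
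\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unknown}]
Work on $\mathcal E_u$ and fix any $1\le s\le n$. Define $X^*$ and $\Delta$ as above, and put $\rho=\Delta^2+\sigma^2\psi(s)+\sigma^2u$. For every $F$ and $\cP$,
\[
\|\Pi_\cP(Y-F)\|^2\le2\|X-F\|^2+2c_1\sigma^2\{L(\cP)+u\},
\]
so $T(Y-F)\le2\|X-F\|^2+2c_1\sigma^2u$. The bound of Theorem~\ref{thm:known} holds on $\mathcal E_u$, and it gives $\mathrm{IC}(\widehat s)\le\mathrm{IC}(s)+\sigma^2\le C\rho$. Both terms of the criterion are nonnegative. Writing $\widehat X=\widehat X^{(\widehat s)}$, we obtain
\begin{equation}\label{eq:ic}
T(Y-\widehat X)\le C\rho,\qquad\sigma^2\psi(\widehat s)\le C\rho .
\end{equation}

The vector $G=X^*-\widehat X$ lies in $\cR_{s+4\widehat s}$. Lemma~\ref{lem:head} provides $\cP$ with $|\cP|\le135\max\{s,\widehat s\}$ and $\|G\|\le2\|\Pi_\cP G\|$. By Lemma~\ref{lem:noise}(a) and \eqref{eq:ic}, $\sigma^2L(\cP)\le C\rho$. Since $G=(Y-\widehat X)-\Xi-(X-X^*)$,
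\[
\|\Pi_\cP G\|\le\sqrt{T(Y-\widehat X)+2c_1\sigma^2L(\cP)}+\sqrt{c_1\sigma^2\{L(\cP)+u\}}+\Delta\le C\sqrt\rho .
\]
Thus $\|\widehat X-X\|\le\|G\|+\Delta\le C\sqrt\rho$. As $s$ was arbitrary, \eqref{eq:main} follows.

If $x\in\cX_s$, take $u=\psi(s)$. Then \eqref{eq:ic} gives $\psi(\widehat s)\le C\psi(s)$. Suppose that $\widehat s=\lambda s$ with $\lambda\ge1$. Because $\log(en/s)\le(1+\log\lambda)\log(en/\widehat s)$, we get $\lambda\le C(1+\log\lambda)$. Hence $\lambda$ is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}]
The upper bound follows by integrating \eqref{eq:main} over $u$. For the lower bound, observe that $\cR_s$ contains every vector $X$ with at most $s$ nonzero entries: take $p=0$ and $q(w)=\prod_{l:X_l\ne0}(w-w_l)$. Restrict to real vectors of this kind. Then $\re Y\sim N(X,\sigma^2I_n)$, and $\im Y$ is independent noise. The minimax squared error for estimating an $s$-sparse mean from one $N(X,\sigma^2I_n)$ observation is at least $c\sigma^2s\log(en/s)$ for all $1\le s\le n$ \citep{BirgeMassart,Rigollet}. The transform is unitary, so the same bound holds over $\cX_s$.
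\end{proof}

\end{document}
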